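\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\be}{\begin{equation}\label}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Hamilton and Li--Yau estimates on CD spaces]
{Optimal Hamilton and Li--Yau gradient estimates\\
under the curvature-dimension condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the optimal form of Hamilton's gradient estimate for the heat flow on
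every $\CD(K,\infty)$ space, and the sharp Li--Yau and parabolic Harnack
inequalities on every $\CD(0,N)$ space. We make no Riemannian, smoothness or
non-branching assumption, so that the flow is nonlinear and degenerate in
general. In particular, the heat flow of a $\CD(K,\infty)$ space turns bounded
functions into Lipschitz functions.

As a main application, we obtain the Gaussian isoperimetric inequality on all
$\CD(K,\infty)$ spaces with $K>0$. The proofs use no Bochner formula. They rest
on a two-point maximum principle, derived directly from the displacement
convexity of the entropy.
\end{abstract}

\maketitle

\section{Introduction}

The estimates of Li--Yau \cite{LY} and Hamilton \cite{Ham} are two of the main
ways in which a lower Ricci bound controls positive solutions of the heat
equation. For a solution $0<u\le M$ on a manifold with
$\mathrm{Ric}\ge-k$, Hamilton's estimate reads
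\be{ham0}
\frac{|\nabla u|^2}{u^2}\le\Big(\frac1t+2k\Big)s,\qquad s=\log\frac Mu .
\ee
Noncompact and local versions were given in \cite{Kot,SZ}. Recently, Chabi and
Souplet \cite{CS} asked for the best function of $s$ in estimates of this type,
and determined its order up to logarithmic factors as $s\to0$. All these works
apply the maximum principle to Bochner's formula.

Since the work of Lott--Villani \cite{LV} and Sturm \cite{St}, a lower Ricci
bound makes sense on any metric measure space, as the curvature-dimension
condition $\CD(K,N)$. Such a space carries a canonical heat flow \cite{AGS1}.
The classical gradient estimates have been extended to it in two situations where
a Bochner inequality is available: when the flow is linear ($\RCD$ spaces), and
when the space is a smooth Finsler manifold. Under the curvature-dimension
condition alone it was not known, as far as we are aware, whether solutions are
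even Lipschitz continuous. We consider the following two questions:
\be{Q1}
\text{Does the $\CD$ condition by itself imply the Hamilton and Li--Yau estimates?}
\ee
\be{Q2}
\text{If so, what is the best Hamilton-type estimate on $\CD(K,\infty)$ spaces?}
\ee
We obtain:

\smallskip
$\bullet$ a positive answer to \eqref{Q1}, with the same constants as on
Riemannian manifolds;

\smallskip
$\bullet$ the exact answer to \eqref{Q2}, for every $K\in\R$ and all times;

\smallskip
$\bullet$ as a main application, the Gaussian isoperimetric inequality of
Bakry--Ledoux on every $\CD(K,\infty)$ space with $K>0$.

\smallskip\noindent
A dimension-free Harnack inequality for the nonlinear flow also follows.

\section{Main results}

\subsection{The optimal Hamilton-type estimate}

Throughout, $(X,d)$ is a complete separable metric space and $m$ is a Borel
measure on $X$ with full support, finite on bounded sets. We write $\Lip f$ for
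the Lipschitz constant of $f$, and
$$
\lip f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},\qquad
\lip^+f(x)=\limsup_{y\to x}\frac{(f(y)-f(x))_+}{d(x,y)}.
$$

The space satisfies $\CD(K,\infty)$ if any two probability measures
$\mu_i=\rho_im$ ($i=0,1$) with finite entropy and second moment are joined by a
geodesic $\mu_\tau=\rho_\tau m$ for the Wasserstein distance $W_2$ such that
\be{CDinf}
\int\rho_\tau\log\rho_\tau\le(1-\tau)\int\rho_0\log\rho_0
+\tau\int\rho_1\log\rho_1-\frac K2\tau(1-\tau)W_2^2(\mu_0,\mu_1).
\ee
Integrals are with respect to $m$ unless indicated otherwise. For $1<N<\infty$,
the condition $\CD(K,N)$ of \cite{St} implies $\CD(K,\infty)$. We use it only
for $K=-k\le0$ and only through the following consequence, the reduced condition
of \cite{BS}. If $\rho_0,\rho_1$ are bounded with bounded supports, there are a
geodesic $(\rho_\tau m)$ and an optimal plan $\pi$ such that
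\be{CDN}
\int\rho_\tau^{1-\frac1N}\ge\int\Big(
\frac{\sinh((1-\tau)\theta)}{\sinh\theta}\rho_0^{-\frac1N}(x)
+\frac{\sinh(\tau\theta)}{\sinh\theta}\rho_1^{-\frac1N}(y)\Big)d\pi(x,y).
\ee
Here $\theta=d(x,y)\sqrt{k/N}$, and functions of $\theta$ are extended by
continuity at $0$.

The Cheeger energy $\Ch(f)=\frac12\int|Df|^2$ is the lower semicontinuous
envelope in $L^2(m)$ of $\frac12\int(\lip f)^2$, defined on Lipschitz functions.
It is convex, with domain $W^{1,2}$, and $|Df|$ is the minimal weak upper
gradient. The heat flow $h_t$ is the gradient flow of $\Ch$ in $L^2(m)$; see
\cite{AGS1}. By a \emph{bounded solution} we mean a function
$$
u(\cdot,t)=c+h_tf,\qquad c\in\R,\quad f\in L^2(m)\cap L^\infty(m).
$$
Finally, $\Phi$ is the standard Gaussian distribution function,
$I=\Phi'\circ\Phi^{-1}$, and
$$
\Sigma(t)=\frac{e^{2Kt}-1}{K}\qquad(\Sigma(t)=2t\ \text{ if }K=0).
$$

\begin{theorem}\label{thmH}
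Let $(X,d,m)$ be a $\CD(K,\infty)$ space, $K\in\R$. Let $u$ be a bounded
solution and $t>0$. Then $u(\cdot,t)$ has a Lipschitz representative, with the
following properties.

\smallskip
{\rm(i)} Assume $0\le u(\cdot,0)\le M$. Unless $u(\cdot,t)\equiv0$ or
$u(\cdot,t)\equiv M$, we have $0<u(\cdot,t)<M$ and
\be{H1}
\Big|\Phi^{-1}\Big(\frac{u(x,t)}M\Big)-\Phi^{-1}\Big(\frac{u(y,t)}M\Big)\Big|
\le\frac{d(x,y)}{\sqrt{\Sigma(t)}},\qquad x,y\in X.
\ee
Consequently $\Lip u(\cdot,t)\le M/\sqrt{2\pi\Sigma(t)}$ and, at every point,
\be{H2}
\frac{(\lip u)^2}{u^2}\le H_K\Big(\log\frac Mu,t\Big),\qquad
H_K(s,t):=\frac{e^{2s}I^2(e^{-s})}{\Sigma(t)} .
\ee

{\rm(ii)} If $u(\cdot,0)$ is Lipschitz, then
$\Lip u(\cdot,t)\le e^{-Kt}\Lip u(\cdot,0)$.
\end{theorem}

\begin{remark}
(i) The function $H_K$ cannot be lowered at any $(s,t)$. Indeed, on the
$\CD(K,\infty)$ space $(\R,e^{-Kx^2/2}dx)$, the solutions with data
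$M\mathbf 1_{(0,j)}$ converge locally smoothly, as $j\to\infty$, to
$M\Phi(x/\sqrt{\Sigma(t)})$. For this function \eqref{H2} is an identity.

(ii) Since $I(p)\le p\sqrt{2\log(1/p)}$, estimate \eqref{H2} contains
\eqref{ham0}. Moreover $H_0(s,t)\sim s/t$ as $s\to\infty$, and
$H_0(s,t)\sim s^2|\log s|/t$ as $s\to0$. These are the orders found on manifolds
in \cite[Theorem~3]{CS}, and the example in (i) shows that the logarithm there
is needed. On manifolds, \eqref{H1} is due to Bakry and Ledoux \cite{BL}; see
also \cite{BGL}.
\end{remark}

\subsection{Li--Yau and Harnack inequalities}

From now on we use the Lipschitz representatives. They are jointly continuous on
$X\times(0,\infty)$, by Theorem~\ref{thmH} and the continuity of the flow in
$L^2$.

\begin{theorem}\label{thmLY}
Let $(X,d,m)$ be a $\CD(-k,N)$ space, with $k\ge0$ and $1<N<\infty$, and let $u$
be a positive bounded solution. Then, a.e.\ in $X\times(0,\infty)$,
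\be{LY1}
\frac{|Du|^2}{u^2}-\Big(1+\frac23kt\Big)\frac{\partial_tu}u
\le\frac N{2t}\Big(1+kt+\frac{k^2t^2}3\Big).
\ee
In particular, if $k=0$, then $|D\log u|^2-\partial_t\log u\le N/(2t)$. In that
case we also have, for all $x,y\in X$ and $0<t<t'$,
\be{LY2}
u(x,t)\le u(y,t')\Big(\frac{t'}t\Big)^{N/2}
\exp\Big(\frac{d^2(x,y)}{4(t'-t)}\Big).
\ee
\end{theorem}

For $k=0$ both inequalities are sharp, as the Euclidean heat kernel shows. For
$k>0$, \eqref{LY1} is the inequality proved on manifolds by Bakry and Qian
\cite{BQ}.

\subsection{A two-point maximum principle}

Both theorems come from the following principle, which compares two solutions
running at speeds $a$ and $b$. We work under one of two assumptions:
\begin{itemize}
\item[(A)] $X$ is a $\CD(K,\infty)$ space, $K\in\R$, and $a=b$;
\item[(B)] $X$ is a $\CD(K,N)$ space, $K\le0$, $1<N<\infty$.
\end{itemize}
We set
$$
\Theta(a,b,\delta)=N(\sqrt a-\sqrt b\,)^2-\frac{a+b}2K\delta^2,
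$$
where the first term is omitted in case (A). An inequality in $(x,y)$ is said to
hold a.e.\ if it holds for all $x$ and $y$ outside one $m$-null set. Dots denote
derivatives in the parameter $r$.

\begin{theorem}\label{thmMP}
Let $t_1,t_2,\lambda,\kappa\in C^1([0,T])$ satisfy $t_1(0)=t_2(0)=0$,
$a:=\dot t_1>0$, $b:=\dot t_2>0$ and $\lambda>0$. Assume {\rm(A)} or {\rm(B)}.
Let $F,G\in C^\infty(\R)$ have positive derivatives, and suppose that
\be{struct}
\Theta(a,b,\delta)+\lambda\delta^2
\Big(a\frac{F''}{F'}(z)-b\frac{G''}{G'}(w)\Big)
\le\frac1\lambda\Big(\frac{\dot\lambda\delta^2}2+\dot\kappa\Big)
\ee
for all $r\in[0,T]$, $\delta\ge0$ and $z,w\in\R$ with
$z-w=\frac12\lambda\delta^2+\kappa$. Let $u,v$ be bounded solutions whose initial
data take values in compact subsets of $F(\R)$ and $G(\R)$, respectively. If
\be{two}
F^{-1}\big(u(x,t_1(r))\big)-G^{-1}\big(v(y,t_2(r))\big)
\le\frac{\lambda(r)}2d^2(x,y)+\kappa(r)\quad\text{a.e.}
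\ee
holds for $r=0$, then it holds for all $r\in[0,T]$.
\end{theorem}

\subsection{Discussion}

On $\RCD$ spaces, Lipschitz regularization is due to Ambrosio, Gigli and
Savar\'e \cite{AGS2}. The Li--Yau inequality was proved there in \cite{GM,J},
using the Bochner inequality of \cite{EKS}, and Hamilton-type estimates in
\cite{JZ,HuZ}. This theory starts from the contraction of the heat flow in $W_2$
and converts it into a gradient bound by linear duality. Neither step is
available in general. The flow is nonlinear, and contraction fails already on
non-Euclidean normed spaces \cite{OS1}. The recent work \cite{Dir} on Li--Yau
inequalities in Dirichlet spaces also concerns linear diffusions.

On Finsler manifolds, Ohta and Sturm \cite{OS2} obtained a Bochner formula and
Li--Yau estimates by linearizing the equation. This requires smooth, strongly
convex norms. In a $\CD$ space, geodesics may branch and the gradient of a
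function may be multivalued, as in $(\R^n,\ell^\infty)$. When $N=\infty$, local
compactness and volume doubling may fail as well, so that the De Giorgi--Moser
theory does not apply.

\begin{remark}
(i) On a manifold, one would prove \eqref{two} by applying the second variation
formula at a first pair of contact points; see for instance \cite{AC}. Instead,
we minimize the $L^2$ distance from $(u,v)$ to the set of pairs that satisfy
\eqref{two}. The key observation is that the Lagrange multiplier of this problem
is an optimal transport plan \emph{whose two marginals both have Sobolev
densities}. We can therefore differentiate the entropy at both ends of the
transport, and \eqref{CDinf} or \eqref{CDN} replaces the second variation. The
Laplacian enters only through its monotonicity.

(ii) Several ingredients have known antecedents. Testing invariance of a set by
projecting on it is classical for convex sets \cite{Br}. The first variation of
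the entropy in Section~\ref{secT} follows ideas of \cite{AGS2} and of Gigli's
Laplacian comparison theorem \cite{G1}. For linear flows, two-point inequalities
with quadratic cost, and the term $N(\sqrt a-\sqrt b)^2$, appear in
\cite{BGL,Ku,EKS}.

(iii) Our results concern solutions on the whole space. We do not treat the
localized estimates of \cite{SZ,CS}.
\end{remark}

\subsection{Further applications}

If $K>0$, a $\CD(K,\infty)$ space has finite mass \cite{St}. For $A\subset X$,
let $A^r=\{x:\ d(x,A)<r\}$.

\begin{theorem}\label{thmIso}
Let $(X,d,m)$ be a $\CD(K,\infty)$ space with $K>0$ and $m(X)=1$. For every
Borel set $A$ with $0<m(A)<1$ and every $r>0$,
\be{iso}
m(A^r)\ge\Phi\big(\Phi^{-1}(m(A))+\sqrt K\,r\big).
\ee
In particular, $\liminf_{r\to0}r^{-1}\big(m(A^r)-m(A)\big)\ge\sqrt K\,I(m(A))$.
\end{theorem}

Equality holds for Gaussian half-lines. The inequality was known for diffusion
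operators \cite{BL}, for $\RCD(K,\infty)$ spaces \cite{AM} and for Finsler
manifolds \cite{O}. The localization method of Cavalletti and Mondino \cite{CM}
gives sharp isoperimetric inequalities without linearity, but it requires
$N<\infty$ and an essentially non-branching space.

We also extend Wang's Harnack inequality \cite{W} to the nonlinear flow.

\begin{theorem}\label{thmW}
Let $(X,d,m)$ be a $\CD(K,\infty)$ space, $0\le f\in L^2(m)\cap L^\infty(m)$ and
$p>1$. For all $x,y\in X$ and $t>0$,
\be{wang}
\big(h_tf(x)\big)^p\le h_t(f^p)(y)\,
\exp\Big(\frac{p\,d^2(x,y)}{2(p-1)\Sigma(t)}\Big).
\ee
\end{theorem}

If $f\le M$, then $h_t(f^p)\le M^{p-1}h_tf$, and \eqref{wang} gives a global
counterpart of the pseudo-Harnack inequality in \cite[Theorem~4]{CS}.

\smallskip
Section~\ref{secT} contains the transport inequality through which curvature
enters. We prove Theorem~\ref{thmMP} in Section~\ref{secMP},
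Theorems~\ref{thmH}--\ref{thmLY} in Section~\ref{secH}, and
Theorems~\ref{thmIso}--\ref{thmW} in Section~\ref{secA}.

\section{A transport inequality}\label{secT}

\subsection{Known tools}

We use Kantorovich duality and the following facts.

\smallskip
(T1) \cite[Section~2.2]{G2} There is a linear differential $f\mapsto Df$, with
values in a normed module of $1$-forms, whose pointwise norm is $|Df|$. It is
local, so it extends to functions that are Sobolev on bounded sets. It obeys the
Leibniz and chain rules. For $1$-forms $\omega,\xi$, put
$$
[\omega,\xi]_\pm=\lim_{h\to0^\pm}\frac{|\omega+h\xi|^2-|\omega|^2}{2h}.
$$
The quotient is monotone in $h$. As in any normed space, $[\cdot,\cdot]_\pm$ is
homogeneous in each argument under multiplication by nonnegative functions, and
\be{br1}
\big|[\omega,\xi]_\pm-[\omega,\xi']_\pm\big|\le|\omega||\xi-\xi'|,\qquad
[\omega,\xi+g\omega]_\pm=[\omega,\xi]_\pm+g|\omega|^2
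\ee
a.e., for bounded $g$. It follows that
\be{br2}
[\xi,\xi-\omega]_--[\omega,\xi-\omega]_+
\ge\big(|\xi|^2-|\xi||\omega|\big)-\big(|\omega||\xi|-|\omega|^2\big)
=\big(|\xi|-|\omega|\big)^2 .
\ee

(T2) \cite[Sections~4--6]{AGS1} For $f\in W^{1,2}$ there are Lipschitz functions
$f_j$ with $f_j\to f$ and $\lip f_j\to|Df|$ in $L^2$. If $f$ is Lipschitz, then
$|Df|\le\lip^+f$ a.e. Moreover, $|Df|$ is an upper gradient of $f$ along almost
every curve, for any finite measure on curves of bounded speed whose time
marginals have uniformly bounded densities.

\smallskip
(T3) \cite[Section~4]{AGS1} The flow $h_t$ is a homogeneous, order preserving
contraction of $L^2$. It preserves constant upper and lower bounds, and it
preserves mass if $m(X)<\infty$. The curve $t\mapsto h_tf$ is continuous on
$[0,\infty)$ and locally Lipschitz on $(0,\infty)$, and
$\int_0^\infty\Ch(h_tf)\,dt<\infty$. For a bounded solution $u$ and a.e.\ $t$,
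the function $\Delta u:=\partial_tu$ satisfies
\be{lap}
\int\zeta\Delta u\le-\int[Du,D\zeta]_-,\qquad\zeta\in W^{1,2}.
\ee

(T4) Every $W_2$-geodesic is the family of time marginals of a measure $\Pi$ on
constant speed geodesics $\gamma:[0,1]\to X$, and the law of
$(\gamma_0,\gamma_1)$ is an optimal plan \cite{Lis}. In a $\CD(K,\infty)$ space,
two probability measures with bounded densities and bounded supports are joined
by some geodesic whose densities are uniformly bounded for $\tau$ near $0$; see
\cite{Ra} and \cite[Section~4]{AGMR}.

\smallskip
(T5) \cite[Part I, Theorem~4.24]{St} In a $\CD(K,\infty)$ space, the balls $B_R$
around a fixed point $x_0$ satisfy $m(B_R)\le e^{C_0R^2}$ for all $R\ge1$ and
some $C_0>0$.

\subsection{The inequality}

A pair $(\varphi,\psi)$ of bounded continuous functions is \emph{admissible} if
$$
\varphi(x)-\psi(y)\le\tfrac12d^2(x,y)\quad\text{for all }x,y\in X.
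$$
Its \emph{contact set} $\Gamma\subset X\times X$ is the set where equality
holds. A finite measure $\pi$ concentrated on $\Gamma$ is an optimal plan, and
any optimal plan with the same marginals is concentrated on $\Gamma$. The pair
$(-\psi,-\varphi)$ is also admissible, with the roles of $x$ and $y$ exchanged.

For $(x,y)\in\Gamma$ and $x'\in X$, we have
$\varphi(x')-\varphi(x)\le\frac12\big(d^2(x',y)-d^2(x,y)\big)$. Hence
\be{cont}
\lip^+\varphi(x)\le d(x,y),\qquad
\varphi(\gamma_0)-\varphi(\gamma_\tau)\ge\Big(\tau-\frac{\tau^2}2\Big)d^2(x,y)
\ee
for every geodesic $\gamma$ from $x$ to $y$. The next lemma is the metric Brenier
theorem of \cite{AGS1}. We recall the proof, because we need the conclusion for
every plan.

\begin{lemma}\label{lemB}
Let $X$ be a $\CD(K,\infty)$ space and $(\varphi,\psi)$ an admissible pair of
Lipschitz functions. Let $\pi$ be concentrated on $\Gamma$, with marginals of
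bounded density and bounded support. Then
$|D\varphi|(x)=|D\psi|(y)=d(x,y)$ for $\pi$-a.e.\ $(x,y)$.
\end{lemma}

\begin{proof}
Normalize $\pi$, denote its marginals by $\mu_0,\mu_1$, and let
$\ell^2=\int d^2d\pi$. Let $(\mu_\tau)$ be the geodesic with bounded densities
from (T4). By \eqref{cont}, (T2) and the Cauchy--Schwarz inequality, for small
$\tau$,
$$
\Big(1-\frac\tau2\Big)\ell^2\le\ell\,
\Big(\frac1\tau\int_0^\tau\!\!\int|D\varphi|^2d\mu_\sigma\,d\sigma\Big)^{1/2}.
$$
As $\sigma\to0$, the densities of $\mu_\sigma$ converge weakly-$*$ in $L^\infty$
to that of $\mu_0$, and their supports stay in a bounded set. Thus
$\int d^2d\pi\le\int|D\varphi|^2d\mu_0$. On the other hand,
$|D\varphi|(x)\le d(x,y)$ $\pi$-a.e., by (T2) and \eqref{cont}. So equality holds
$\pi$-a.e. The statement for $\psi$ follows by symmetry.
\end{proof}

\begin{proposition}\label{propT}
Let $a,b>0$ and assume {\rm(A)} or {\rm(B)}. Let $\chi\ge0$ be a nonzero
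Lipschitz function with bounded support. Let $\rho_0,\rho_1\in W^{1,2}$ satisfy
$c_1\chi^2\le\rho_i\le c_2\chi^2$ for some $c_1,c_2>0$. Let $(\varphi,\psi)$ be
an admissible pair of Lipschitz functions, and $\pi$ a measure concentrated on
$\Gamma$ with marginals $\rho_0m$ and $\rho_1m$. Set
$$
\mathcal A_0=-\int[D\varphi,D\rho_0]_+,\qquad
\mathcal A_1=-\int[-D\psi,D\rho_1]_+ .
$$
Then
\be{transp}
a\mathcal A_0+b\mathcal A_1\le\int\Theta\big(a,b,d(x,y)\big)\,d\pi(x,y).
\ee
\end{proposition}

Formally, the left side is $\int\big(a\Delta\varphi(x)-b\Delta\psi(y)\big)d\pi$.

\begin{proof}
Let $\Omega=\{\chi>0\}$, and let $S$ be a ball containing all geodesics with
endpoints in $\Omega$. Define
$$
\begin{array}{llll}
q=1,&U(\rho)=\rho\log\rho,&V(z)=1+\log z&\text{in case (A)},\\[1mm]
q=\frac N{N-1},&U(\rho)=-N\rho^{1-1/N},&V(z)=-(N-1)z^{-1/(N-1)}
&\text{in case (B)}.
\end{array}
$$
In both cases $V'(z)=z^{-q}$ and, by convexity of $U$,
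\be{tang}
U(\rho)\ge\rho V(z)-z\quad(\rho\ge0,\ z>0),\qquad
\text{with equality if }\rho=z^q.
\ee

\smallskip
{\bf Step 1.} {\it First variation for a Lipschitz weight.}
Let $\zeta$ be Lipschitz, with $\frac12c_1\chi^2\le\zeta\le2c_2\chi^2$. The plan
$\tilde\pi=(\zeta^q/\rho_0)(x)\,\pi$ is concentrated on $\Gamma$. Its marginals
have bounded densities $\tilde\rho_0=\zeta^q$ and $\tilde\rho_1$. Join them by a
geodesic $(\tilde\rho_\tau m)$ satisfying \eqref{CDinf} in case (A) and
\eqref{CDN} in case (B). By homogeneity, these inequalities do not require the
common mass to be $1$. Let $\Pi$ be a lift as in (T4), and set
$\mathcal U(\tau)=\int U(\tilde\rho_\tau)$. We claim that, for every $h>0$,
\be{first}
\limsup_{\tau\to0}\frac{\mathcal U(0)-\mathcal U(\tau)}\tau
\le\int_\Omega\frac{(\lip(\varphi+h\zeta))^2-|D\varphi|^2}{2h}.
\ee

Fix $\sigma>0$ and apply \eqref{tang} on $S$ with $z=\zeta+\sigma\tau$. Since
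$\mathcal U(0)=\int_\Omega(\tilde\rho_0V(\zeta)-\zeta)$ and $V$ is increasing, we
get
$$
\frac{\mathcal U(0)-\mathcal U(\tau)}\tau\le
\int\frac{V(\zeta(\gamma_0)+\sigma\tau)-V(\zeta(\gamma_\tau)+\sigma\tau)}\tau
\,d\Pi(\gamma)+\sigma m(S).
$$
We have $|\zeta(\gamma_\tau)-\zeta(\gamma_0)|\le C\tau$, so both arguments of $V$
are at least $\frac\sigma{\sigma+C}\zeta(\gamma_0)$. The integrand is therefore
bounded by $C_\sigma\zeta^{-q}(\gamma_0)$, whose $\Pi$-integral is
$C_\sigma m(\Omega)<\infty$.

By Lemma~\ref{lemB}, $\Pi$-a.e.\ $\gamma$ has length
$\ell=|D\varphi|(\gamma_0)$. Writing $h\zeta=(\varphi+h\zeta)-\varphi$ and using
\eqref{cont}, we find
$$
h\limsup_{\tau\to0}\frac{\zeta(\gamma_0)-\zeta(\gamma_\tau)}\tau
\le\ell\lip(\varphi+h\zeta)(\gamma_0)-\ell^2
\le\frac{(\lip(\varphi+h\zeta))^2-|D\varphi|^2}2(\gamma_0).
$$
Since $V'(\zeta)\tilde\rho_0=1$ on $\Omega$, Fatou's lemma and then $\sigma\to0$
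give \eqref{first}.

\smallskip
{\bf Step 2.} {\it Use of curvature.}
We bound the left side of \eqref{first} from below by a quantity
$-\mathcal B(\zeta)$. In case (A), \eqref{CDinf} allows us to take
$$
\mathcal B(\zeta)=\int\tilde\rho_1\log\tilde\rho_1-\int\zeta\log\zeta
-\frac K2\int d^2d\tilde\pi .
$$

In case (B), Lemma~\ref{lemB} shows that, for every optimal plan with the
marginals of $\tilde\pi$, we have $\theta=|D\varphi|(x)\sqrt{k/N}
=|D\psi|(y)\sqrt{k/N}$ a.e. The right side of \eqref{CDN} is thus the same for
all these plans, and we may compute it with $\tilde\pi$. Differentiating at
$\tau=0$ gives the lower bound
$$
-N\int\theta\coth\theta\;\zeta(x)\,dm(x)
+N\int\frac\theta{\sinh\theta}\,\tilde\rho_1^{1/q}(y)\,dm(y).
$$
In terms of conditional expectations under $\pi$, we have
$\tilde\rho_1=\rho_1\,\mathbb E[(\zeta^q/\rho_0)(x)\,|\,y]$. By Jensen's
inequality,
$\tilde\rho_1^{1/q}\ge\rho_1^{1/q}\,\mathbb E[(\zeta\rho_0^{-1/q})(x)\,|\,y]$.
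We may therefore take
$$
\mathcal B(\zeta)=N\int\Big(\theta\coth\theta-\frac\theta{\sinh\theta}Z\Big)
\frac\zeta{\rho_0}(x)\,d\pi,\qquad
Z:=\Big(\frac{\rho_0(x)}{\rho_1(y)}\Big)^{1/N}.
$$
Both $Z$ and $1/Z$ belong to $L^1(\pi)$, since $\rho_0$ and $\rho_1$ are bounded
with bounded supports.

\smallskip
{\bf Step 3.} {\it Approximation.}
Fix $h>0$ and let $g=\varphi+h\rho_0$. Apply (T2) to $g$ times a cut-off equal to
$1$ near $\overline\Omega$. We obtain Lipschitz functions $g_j$ with $g_j\to g$
a.e.\ in $\Omega$ and $\lip g_j\to|Dg|$ in $L^2(\Omega)$. Let $\zeta_j$ be the
truncation of $(g_j-\varphi)/h$ between $\frac12c_1\chi^2$ and $2c_2\chi^2$. Then
$\zeta_j\to\rho_0$ a.e.

On the open set where $(g_j-\varphi)/h$ lies strictly between the two bounds,
$\lip(\varphi+h\zeta_j)=\lip g_j$. The rest of $\Omega$ has measure tending to
$0$, and there $\lip(\varphi+h\zeta_j)\le\lip g_j+C$. Hence
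$\lip(\varphi+h\zeta_j)\to|Dg|$ in $L^2(\Omega)$.

The ratios $\zeta_j/\rho_0$ are uniformly bounded, so
$\mathcal B(\zeta_j)\to\mathcal B(\rho_0)$ by dominated convergence. In case (A)
this uses that the corresponding $\tilde\rho_1$ are uniformly bounded and
converge to $\rho_1$ in $L^1(\Omega)$. Steps 1 and 2 now give
$$
\int_\Omega\frac{|D\varphi+hD\rho_0|^2-|D\varphi|^2}{2h}\ge-\mathcal B(\rho_0).
$$
Since $D\rho_0=0$ a.e.\ outside $\Omega$, letting $h\to0$ yields
$\mathcal A_0\le\mathcal B(\rho_0)$.

\smallskip
{\bf Step 4.} {\it Conclusion.}
We apply the same bound to $(-\psi,-\varphi)$, exchanging $\rho_0$ and $\rho_1$.
In case (A) the entropies cancel, and
$\mathcal A_0+\mathcal A_1\le-K\int d^2d\pi$. In case (B), using
$aZ+b/Z\ge2\sqrt{ab}$, we obtain
\begin{align*}
a\mathcal A_0+b\mathcal A_1
&\le N\int\Big((a+b)\theta\coth\theta
-2\sqrt{ab}\,\frac\theta{\sinh\theta}\Big)d\pi\\
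&=N\int\Big((\sqrt a-\sqrt b\,)^2\frac\theta{\sinh\theta}
+(a+b)\,\theta\tanh\frac\theta2\Big)d\pi .
\end{align*}
As $\theta\le\sinh\theta$ and $N\theta\tanh(\theta/2)\le kd^2/2$, this proves
\eqref{transp}.
\end{proof}

\section{Proof of Theorem~\ref{thmMP}}\label{secMP}

We abbreviate $u=u(\cdot,t_1(r))$ and $v=v(\cdot,t_2(r))$, and set
$$
\alpha(z)=F(\lambda(r)z+\kappa(r)),\qquad\beta(z)=G(\lambda(r)z).
$$
Then \eqref{two} says that
$\alpha^{-1}(u(x))-\beta^{-1}(v(y))\le\frac12d^2(x,y)$ a.e. By (T3), there is
$A>0$ such that $|\alpha^{-1}(u)|\le A$ and $|\beta^{-1}(v)|\le A$ for all
$r\in[0,T]$.

Let $\bar a=\max_{[0,T]}\max(a,b)$, and let $C_0$ be as in (T5). By iteration, it
suffices to show that if \eqref{two} holds at $r_0$, then it holds at every
$r_1\le T$ with $0<r_1-r_0\le(40\bar aC_0)^{-1}$. The proof involves a large
parameter $R$ and a small parameter $\eps>0$. Constants $C$ are independent of
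$r,R,\eps$, while constants $C_R$ may also depend on $R$.

\smallskip
{\bf Step 1.} {\it Cut-off.}
We use a moving weight, as in the usual uniqueness proofs for the heat equation
\cite{Gr}. Let $\Lambda=10C_0R$. For large $R$, there is a smooth function
$\vartheta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\Lambda R,\infty)$,
such that
$$
0\le-\vartheta'\le\vartheta+e^{-\Lambda R/2}.
$$
Indeed, the solution of the corresponding equation goes from $1$ to $0$ in time
at most $1+\Lambda R/2$. We extend it by constants, translate and mollify. For
$r\in[r_0,r_1]$, put
$$
\chi(x,r)=\vartheta\Big(\Lambda\big(d(x_0,x)-R+2\bar a\Lambda(r-r_0)\big)\Big).
$$
Then $\chi=1$ on $B_{R/2}$, $\chi=0$ outside $B_{2R}$, and $\dot\chi\le0$.
Moreover,
\be{cut}
2\bar a|D\chi|^2+\chi\dot\chi
\le2\bar a\Lambda^2|\vartheta'|\big(|\vartheta'|-\vartheta\big)
\le CR^2e^{-5C_0R^2}\,\mathbf 1_{B_{2R}} .
\ee

\smallskip
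{\bf Step 2.} {\it The minimization problem and its multiplier.}
For an admissible pair $(\varphi,\psi)$, define
$$
\eta_0=(u-\alpha(\varphi))_+,\qquad\eta_1=(\beta(\psi)-v)_+,
$$
$$
\mathcal J(r,\varphi,\psi)=\int\chi^2
\Big(\frac{\eta_0^2+\eta_1^2}2+\eps(\psi-\varphi)\Big).
$$
Admissibility gives $\psi\ge\varphi$, so all terms are nonnegative. The term in
$\eps$ will provide the lower bounds on the densities required in
Proposition~\ref{propT}. Let $J(r)$ be the infimum of $\mathcal J$ over
admissible pairs.

The following three operations preserve admissibility and do not increase
$\mathcal J$:
\begin{itemize}
\item truncating both functions to $[-A,A]$;
\item replacing $\varphi$ by $\inf_y\big(\psi(y)+\frac12d^2(\cdot,y)\big)$;
\item replacing $\psi$ by $\sup_x\big(\varphi(x)-\frac12d^2(x,\cdot)\big)$.
\end{itemize}
Performed in this order, they produce $L$-Lipschitz functions with values in
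$[-A,A]$, where $L$ depends only on $A$. Let $\mathcal C$ be the set of
admissible pairs with these two properties. Since $X$ is separable, $\mathcal C$
is sequentially compact for pointwise convergence. Hence $J(r)$ is attained in
$\mathcal C$. On $\mathcal C$ we have $\eta_0,\eta_1\le C$.

Let $(\varphi,\psi)\in\mathcal C$ be a minimizer, and set
$$
\hat\rho_0=\chi^2\eta_0\,\alpha'(\varphi),\qquad
\hat\rho_1=\chi^2\eta_1\,\beta'(\psi),\qquad
\rho_i=\hat\rho_i+\eps\chi^2 .
$$
The admissible pairs form a convex set. Differentiating $\mathcal J$ along the
segment towards another admissible pair $(\tilde\varphi,\tilde\psi)$, we get
$$
\int\tilde\varphi\rho_0-\int\tilde\psi\rho_1\le\int\varphi\rho_0-\int\psi\rho_1 .
$$
The choices $(\varphi+1,\psi+1)$ and $(\varphi-1,\psi-1)$ show that
$\int\rho_0=\int\rho_1$. Thus $(\varphi,\psi)$ solves the dual Kantorovich
problem for $\rho_0m$ and $\rho_1m$. Consequently, there is a plan $\pi$ with
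these marginals which is concentrated on $\Gamma$. For $r>0$ we have
$\rho_i\in W^{1,2}$ and $\eps\chi^2\le\rho_i\le C\chi^2$, so Lemma~\ref{lemB} and
Proposition~\ref{propT} apply.

We also record that
\be{init}
J(r_0)\le C_R\,\eps .
\ee
Indeed, let $X_0$ be a set of full measure, hence dense, on which \eqref{two}
holds at $r_0$. Take
$\psi=\sup_{x\in X_0}\big(\alpha^{-1}(u(x))-\frac12d^2(x,\cdot)\big)$ and
$\varphi=\inf_y\big(\psi(y)+\frac12d^2(\cdot,y)\big)$. This pair is admissible,
takes values in $[-A,A]$, and has $\eta_0=\eta_1=0$ on $X_0$.

\smallskip
{\bf Step 3.} {\it Differential inequality.}
By (T3), the functions $\mathcal J(\cdot,\varphi,\psi)$ with
$(\varphi,\psi)\in\mathcal C$ are equicontinuous on $[r_0,r_1]$, and uniformly
Lipschitz on compact subsets of $(r_0,r_1]$. So $J$ is continuous on $[r_0,r_1]$
and locally Lipschitz on $(r_0,r_1]$.

For a.e.\ $r$, the function $J$ and the curves $u,v$ are differentiable at $r$.
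Fix such an $r$ and a minimizer $(\varphi,\psi)\in\mathcal C$. The nonnegative
function $\mathcal J(\cdot,\varphi,\psi)-J$ vanishes at $r$, so its derivative
does too. Dropping a nonpositive term in $\eps$, we obtain
\be{dJ}
\begin{aligned}
\dot J\le{}&a\int\chi^2\eta_0\Delta u-b\int\chi^2\eta_1\Delta v\\
&-\int\hat\rho_0\frac{\dot\lambda\varphi+\dot\kappa}\lambda
+\int\hat\rho_1\frac{\dot\lambda\psi}\lambda
+\int\chi\dot\chi\,(\eta_0^2+\eta_1^2).
\end{aligned}
\ee

Let $\omega=\alpha'(\varphi)D\varphi$. On $\{\eta_0>0\}$ we have
$D\eta_0=Du-\omega$. By the Leibniz rule and \eqref{br1}, on this set,
\begin{align*}
[Du,D(\chi^2\eta_0)]_-&\ge\chi^2[Du,Du-\omega]_--2\chi\eta_0|D\chi||Du|,\\
[D\varphi,D\hat\rho_0]_+&\le\chi^2[\omega,Du-\omega]_++2\chi\eta_0|D\chi||\omega|
+\hat\rho_0\frac{\alpha''}{\alpha'}(\varphi)|D\varphi|^2 .
\end{align*}
Both left sides vanish a.e.\ on $\{\eta_0=0\}$. We subtract the two inequalities
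and use \eqref{br2}. The resulting error satisfies
\begin{align*}
2\chi\eta_0|D\chi|\big(|Du|+|\omega|\big)-\chi^2\big(|Du|-|\omega|\big)^2
&\le4\chi\eta_0|D\chi||Du|+\eta_0^2|D\chi|^2\\
&\le2\eta_0^2|D\chi|^2+4|Du|^2\,\mathbf 1_{X\setminus B_{R/2}} .
\end{align*}
Replacing $\hat\rho_0$ by $\rho_0$ costs at most $C_R\eps$, since
$|D\varphi|\le L$. Hence \eqref{lap} gives
\be{est0}
\int\chi^2\eta_0\Delta u\le\mathcal A_0
+\int\rho_0\frac{\alpha''}{\alpha'}(\varphi)|D\varphi|^2
+2\int\eta_0^2|D\chi|^2+4\int_{X\setminus B_{R/2}}|Du|^2+C_R\eps .
\ee
The same argument, applied to $-v$, $-\psi$ and $z\mapsto-\beta(-z)$, gives
\be{est1}
-\int\chi^2\eta_1\Delta v\le\mathcal A_1
-\int\rho_1\frac{\beta''}{\beta'}(\psi)|D\psi|^2
+2\int\eta_1^2|D\chi|^2+4\int_{X\setminus B_{R/2}}|Dv|^2+C_R\eps .
\ee

Insert \eqref{est0} and \eqref{est1} in \eqref{dJ}, and replace the remaining
$\hat\rho_i$ by $\rho_i$. We write the integrals against $\rho_0$ and $\rho_1$ as
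integrals against $\pi$. Put $\delta=d(x,y)$, $z=\lambda\varphi(x)+\kappa$ and
$w=\lambda\psi(y)$. For $\pi$-a.e.\ $(x,y)$, we have
$$
\varphi(x)-\psi(y)=\tfrac12\delta^2,\qquad z-w=\tfrac12\lambda\delta^2+\kappa,
\qquad|D\varphi|(x)=|D\psi|(y)=\delta .
$$
By Proposition~\ref{propT}, the terms containing $\mathcal A_i$ or $\rho_i$ add
up to at most
$$
\int\Big\{\Theta(a,b,\delta)
+\lambda\delta^2\Big(a\frac{F''}{F'}(z)-b\frac{G''}{G'}(w)\Big)
-\frac1\lambda\Big(\frac{\dot\lambda\delta^2}2+\dot\kappa\Big)\Big\}d\pi .
$$
This is nonpositive by \eqref{struct}. The terms containing $\eta_i^2$ are
controlled by \eqref{cut} and (T5). We conclude that, for a.e.\ $r$,
\be{dJ2}
\dot J\le C_R\,\eps+CR^2e^{-C_0R^2}
+4\bar a\int_{X\setminus B_{R/2}}\big(|Du|^2+|Dv|^2\big).
\ee

\smallskip
{\bf Step 4.} {\it Completion of the proof.}
Since $a$ and $b$ are bounded away from $0$, (T3) shows that $|Du|^2+|Dv|^2$ is
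integrable on $X\times[0,T]$. Integrating \eqref{dJ2} and using \eqref{init}, we
see that $J(r_1)\to0$ if first $\eps\to0$ and then $R\to\infty$. Hence there are
$R_j\to\infty$ and pairs $(\varphi_j,\psi_j)\in\mathcal C$ for which
$\int_{B_{R_j/2}}(\eta_0^2+\eta_1^2)\to0$ at $r=r_1$. A subsequence converges
pointwise to an admissible pair $(\varphi,\psi)$. By Fatou's lemma,
$u\le\alpha(\varphi)$ and $\beta(\psi)\le v$ a.e. This gives \eqref{two} at
$r_1$. \qed

\section{Proof of Theorems~\ref{thmH} and \ref{thmLY}}\label{secH}

\subsection{Proof of Theorem~\ref{thmH}}

Theorem~\ref{thmMP} only allows quadratic functions of the distance. We reach
affine ones as envelopes of parabolas.

\begin{proposition}\label{propG}
Let $X$ be a $\CD(K,\infty)$ space, $\sigma_0>0$ and $\xi\ge0$. Set
$\sigma(t)=\big(\sigma_0^2e^{2Kt}+\Sigma(t)\big)^{1/2}$. Let $u,v$ be bounded
solutions whose initial data take values in a compact subset of $(0,1)$. If
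\be{G}
\Phi^{-1}(u(x,t))-\Phi^{-1}(v(y,t))\le\frac{d(x,y)-\xi e^{Kt}}{\sigma(t)}
\quad\text{a.e.}
\ee
holds for $t=0$, then it holds for all $t>0$.
\end{proposition}

\begin{proof}
Fix $T>0$ and take $t_1=t_2=r$. We have $\frac d{dr}\sigma^2=2+2K\sigma^2$, so the
function $g=\sigma e^{-Kr}$ satisfies $\dot g=g/\sigma^2$. For a constant
$c\in\R$, put
$$
\nu=\frac12\Big(cg+\frac\xi g\Big),\qquad
\kappa=\frac12\Big(cg-\frac\xi g\Big),\qquad
\lambda=\frac1{2\nu\sigma^2}.
$$
We can choose $c$ so that $\nu(T)$ is any prescribed positive number. Then
$\nu>0$ on $[0,T]$. This is clear if $c\ge0$, and if $c<0$ it holds because
$2\nu g=cg^2+\xi$ is decreasing. From $\dot\nu=\kappa/\sigma^2$ and
$\dot\kappa=\nu/\sigma^2$, we get
$$
\dot\kappa=2\lambda\nu^2,\qquad
\dot\lambda/\lambda=-2\lambda\kappa-4\lambda\nu-2K .
$$
Take $F=G=\Phi$, so that $(F''/F')(z)=-z$. With $Y=\frac12\lambda\delta^2$,
condition \eqref{struct} multiplied by $\lambda$ becomes
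$$
2\lambda Y^2+\big(2\lambda\kappa+2K+\dot\lambda/\lambda\big)Y+\dot\kappa\ge0 .
$$
The left side equals $2\lambda(Y-\nu)^2$, so \eqref{struct} holds. Finally,
$$
\frac\lambda2d^2+\kappa=\frac{d^2}{4\nu\sigma^2}+\nu-\frac{\xi e^{Kr}}\sigma,
\qquad\text{and}\qquad
\inf_{\nu>0}\Big(\frac{d^2}{4\nu\sigma^2}+\nu\Big)=\frac d\sigma .
$$
Thus \eqref{G} at $t=0$ implies \eqref{two} at $r=0$. Theorem~\ref{thmMP} gives
\eqref{two} at $r=T$. Taking the infimum over rational values of $\nu(T)$, we
obtain \eqref{G} at $t=T$.
\end{proof}

To prove (i), we may assume $M=1$. Write $u=c+h_tf$. Choose Lipschitz functions
$f_j\to f$ in $L^2$ with $0\le c+f_j\le1$. They are obtained by truncation; note
that $c\in[0,1]$ if $m(X)=\infty$. For $j\ge3$,
\be{approx}
u_j=\frac1j+\Big(1-\frac2j\Big)\big(c+h_tf_j\big)
\ee
is a bounded solution with values in $[\frac1j,1-\frac1j]$, and
$\Phi^{-1}(u_j(\cdot,0))$ is Lipschitz. Apply Proposition~\ref{propG} to the pair
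$(u_j,u_j)$, with $\xi=0$ and $\sigma_0$ small. We get
$$
u_j(x,t)\le\Phi\Big(\Phi^{-1}(u_j(y,t))+d(x,y)/\sqrt{\Sigma(t)}\Big)
\quad\text{a.e.}
$$
A subsequence of $u_j(\cdot,t)$ converges a.e.\ to $u(\cdot,t)$. So $u$ satisfies
the same inequality, with $\Phi^{-1}(0)=-\infty$ and $\Phi^{-1}(1)=+\infty$. This
gives the stated alternative and \eqref{H1} on a set of full measure. That set is
dense, so $u(\cdot,t)$ extends to a function satisfying \eqref{H1} everywhere.
The Lipschitz bound and \eqref{H2} follow from the chain rule. After adding a
constant, this also provides the Lipschitz representative of any bounded
solution.

To prove (ii), let $L=\Lip u(\cdot,0)$ and $\lambda_0>0$. Apply
Theorem~\ref{thmMP} with $v=u$, $F=G=\mathrm{id}$, $t_1=t_2=r$,
$\lambda=\lambda_0e^{-2Kr}$ and $\kappa=L^2/(2\lambda_0)$. Then \eqref{struct} is
an equality, and
$$
u(x,t)-u(y,t)\le\frac{\lambda_0}2e^{-2Kt}d^2(x,y)+\frac{L^2}{2\lambda_0}.
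$$
Minimizing in $\lambda_0$ gives (ii). \qed

\subsection{Proof of Theorem~\ref{thmLY}}

We may assume $u\le1$. The functions \eqref{approx} then converge to $u$ at every
point of $X\times(0,\infty)$, since they are uniformly Lipschitz at each positive
time. So, to prove \eqref{LY2} and \eqref{infH} below, we may assume that
$u(\cdot,0)$ is Lipschitz and bounded away from $0$. Set $U=\log u$ and
$L=\Lip U(\cdot,0)$.

We apply Theorem~\ref{thmMP} with $v=u$, $F=G=\exp$ and $\lambda=1/\ell$.
Condition \eqref{struct} and the initial inequality hold as soon as
\be{ode}
\dot\ell=2(b-a)-k(a+b)\ell,\qquad
\dot\kappa\ge\frac{N(\sqrt a-\sqrt b\,)^2}\ell,\qquad
\kappa(0)\ge\frac{L^2\ell(0)}2 .
\ee
Under \eqref{ode}, we therefore have
\be{genH}
U(x,t_1(r))-U(y,t_2(r))\le\frac{d^2(x,y)}{2\ell(r)}+\kappa(r),\qquad x,y\in X.
\ee

\smallskip
{\bf Step 1.} {\it Proof of \eqref{LY2}.}
Let $k=0$ and $0<\eps<t<t'$. For $r\in[0,t-\eps]$, define $P=r+\eps$, and define
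$Q>P$ by
$$
\frac1P-\frac1Q=\frac1t-\frac1{t'} .
$$
Take $t_1=r$ and $t_2=Q-Q(0)$, so that $a=1$ and $b=Q^2/P^2$. Let
$$
\ell=2(Q-P),\qquad\kappa=\frac{L^2\ell(0)}2+\frac N2\log\frac QP .
$$
Then $\dot\kappa=\frac N2(Q-P)/P^2=N(\sqrt b-1)^2/\ell$, so \eqref{ode} holds. At
$r=t-\eps$ we have $P=t$ and $Q=t'$. As $\eps\to0$, both $Q(0)$ and $\ell(0)$
tend to $0$, and \eqref{genH} becomes \eqref{LY2}.

\smallskip
{\bf Step 2.} {\it Proof of \eqref{LY1}.}
Let $k\ge0$, $t>0$ and $0<\eps<1$. For $r\in[0,t]$ and small $h>0$, set
$$
q=(r+\eps)^2,\qquad g=\frac{\dot q+2kq}{2-hkq},
$$
$$
t_1=r,\qquad t_2=r+h\int_0^rg,\qquad\ell=hq,\qquad
\kappa=h\Big(\frac{L^2\eps^2}2+\frac N4\int_0^r\frac{g^2}q\Big).
$$
Here $a=1$ and $b=1+hg$. The choice of $g$ gives the equation in \eqref{ode}, and
the inequality for $\dot\kappa$ follows from $\sqrt b-1\le hg/2$. Let $\eps\to0$
in \eqref{genH}. The limit of $g$ is $r(1+kr)(1+O(h))$, so that
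\be{infH}
U(x,t)-U\big(y,t+hp_1+O(h^2)\big)\le\frac{d^2(x,y)}{2ht^2}+hp_2+O(h^2).
\ee
The terms $O(h^2)$ are independent of $u,x,y$, and
$$
p_1=\frac{t^2}2\Big(1+\frac23kt\Big),\qquad
p_2=\frac{Nt}4\Big(1+kt+\frac{k^2t^2}3\Big).
$$

By (T3), Fubini's theorem and the continuity of $u$, the function $u(y,\cdot)$ is
locally absolutely continuous on $(0,\infty)$ for a.e.\ $y$. Hence
$\partial_tU(y,t)$ exists for a.e.\ $(y,t)$. At such a point, let
$n=\lip^+U(\cdot,t)(y)$, which is finite by Theorem~\ref{thmH}. If $n>0$, choose
$x_j\to y$ realizing this slope, and use \eqref{infH} with $x=x_j$ and
$h=d(x_j,y)/(nt^2)$. If $n=0$, take $x=y$ and $h\to0$. Dividing by $h$ and
passing to the limit, we get in both cases
$$
\tfrac12t^2n^2\le p_1\,\partial_tU(y,t)+p_2 .
$$
Since $|DU|\le\lip^+U$ a.e., this is \eqref{LY1}. \qed

\section{Proof of Theorems~\ref{thmIso} and \ref{thmW}}\label{secA}

\subsection{Proof of Theorem~\ref{thmIso}}

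Let $\xi,\eps>0$ with $\xi+\eps<r$, and set
$w=\eps-\min\big(d(\cdot,A),r\big)$. For $\sigma_0>0$, let $u,v$ be the solutions
with initial data
$$
u_0=\Phi(w/\sigma_0),\qquad v_0=\Phi\big((w+\xi)/\sigma_0\big).
$$
Since $w$ is bounded and $1$-Lipschitz, \eqref{G} holds at $t=0$.
Proposition~\ref{propG} with $x=y$ gives
$$
\Phi^{-1}(v(x,t))\ge\Phi^{-1}(u(x,t))+\xi e^{Kt}/\sigma(t).
$$
As $t\to\infty$, the Lipschitz constants of $u$ and $v$ tend to $0$, by
Theorem~\ref{thmH}. These functions are bounded and their means are conserved, so
they converge pointwise to their means. Therefore
$$
\int v_0\ge\Phi\Big(\Phi^{-1}\Big(\int u_0\Big)
+\frac\xi{\sqrt{\sigma_0^2+1/K}}\Big).
$$
Now let $\sigma_0\to0$. We have $w>0$ on $A$ and $w+\xi<0$ outside $A^r$. Hence
$\liminf\int u_0\ge m(A)$ and $\limsup\int v_0\le m(A^r)$. It follows that
$m(A^r)\ge\Phi\big(\Phi^{-1}(m(A))+\sqrt K\,\xi\big)$. Letting $\xi\to r$ proves
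\eqref{iso}. \qed

\subsection{Proof of Theorem~\ref{thmW}}

By approximation as in Section~\ref{secH}, we may assume that $f$ is Lipschitz.
For $\eps>0$, let $u$ and $v$ be the bounded solutions with data $\eps+f$ and
$(\eps+f)^p$, and let $L=\Lip\big(p\log(\eps+f)\big)$. For $\ell_0>0$, apply
Theorem~\ref{thmMP} with $F(z)=e^{z/p}$, $G(z)=e^z$, $t_1=t_2=r$ and
$$
\frac1\lambda=\ell=\ell_0e^{2Kr}+\Big(1-\frac1p\Big)\Sigma(r),\qquad
\kappa=\frac{L^2\ell_0}2 .
$$
Inequality \eqref{two} holds at $r=0$. Since $\dot\ell=2K\ell+2(1-1/p)$,
condition \eqref{struct} is an equality. Letting $\ell_0\to0$, we obtain
$$
p\log u(x,t)-\log v(y,t)\le\frac{p\,d^2(x,y)}{2(p-1)\Sigma(t)} .
$$
Finally, $(\eps+f)^p-\eps^p\to f^p$ in $L^2$ as $\eps\to0$, and \eqref{wang}
follows. \qed

\begin{thebibliography}{99}

\bibitem{AGMR}
L. Ambrosio, N. Gigli, A. Mondino, T. Rajala,
{\it Riemannian Ricci curvature lower bounds in metric measure spaces with
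$\sigma$-finite measure}, Trans. Amer. Math. Soc. 367 (2015), 4661--4701.

\bibitem{AGS1}
L. Ambrosio, N. Gigli, G. Savar\'e,
{\it Calculus and heat flow in metric measure spaces and applications to spaces
with Ricci bounds from below}, Invent. Math. 195 (2014), 289--391.

\bibitem{AGS2}
L. Ambrosio, N. Gigli, G. Savar\'e,
{\it Metric measure spaces with Riemannian Ricci curvature bounded from below},
Duke Math. J. 163 (2014), 1405--1490.

\bibitem{AM}
L. Ambrosio, A. Mondino,
{\it Gaussian-type isoperimetric inequalities in $\RCD(K,\infty)$ probability
spaces for positive $K$}, Rend. Lincei Mat. Appl. 27 (2016), 497--514.

\bibitem{AC}
B. Andrews, J. Clutterbuck,
{\it Sharp modulus of continuity for parabolic equations on manifolds and lower
bounds for the first eigenvalue}, Anal. PDE 6 (2013), 1013--1024.

\bibitem{BS}
K. Bacher, K.-T. Sturm,
{\it Localization and tensorization properties of the curvature-dimension
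condition for metric measure spaces}, J. Funct. Anal. 259 (2010), 28--56.

\bibitem{BGL}
D. Bakry, I. Gentil, M. Ledoux,
{\it On Harnack inequalities and optimal transportation},
Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015), 705--727.

\bibitem{BL}
D. Bakry, M. Ledoux,
{\it L\'evy--Gromov's isoperimetric inequality for an infinite dimensional
diffusion generator}, Invent. Math. 123 (1996), 259--281.

\bibitem{BQ}
D. Bakry, Z. Qian,
{\it Harnack inequalities on a manifold with positive or negative Ricci
curvature}, Rev. Mat. Iberoam. 15 (1999), 143--179.

\bibitem{Br}
H. Brezis,
{\it Op\'erateurs maximaux monotones et semi-groupes de contractions dans les
espaces de Hilbert}, North-Holland, 1973.

\bibitem{CM}
F. Cavalletti, A. Mondino,
{\it Sharp and rigid isoperimetric inequalities in metric-measure spaces with
lower Ricci curvature bounds}, Invent. Math. 208 (2017), 803--849.

\bibitem{CS}
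L.D. Chabi, Ph. Souplet,
{\it Optimal Hamilton-type gradient estimates and large time heat kernel bounds
for noncompact manifolds}, arXiv preprint (2025).

\bibitem{EKS}
M. Erbar, K. Kuwada, K.-T. Sturm,
{\it On the equivalence of the entropic curvature-dimension condition and
Bochner's inequality on metric measure spaces},
Invent. Math. 201 (2015), 993--1071.

\bibitem{GM}
N. Garofalo, A. Mondino,
{\it Li--Yau and Harnack type inequalities in $\RCD^*(K,N)$ metric measure
spaces}, Nonlinear Anal. 95 (2014), 721--734.

\bibitem{G1}
N. Gigli,
{\it On the differential structure of metric measure spaces and applications},
Mem. Amer. Math. Soc. 236 (2015), no.~1113.

\bibitem{G2}
N. Gigli,
{\it Nonsmooth differential geometry: an approach tailored for spaces with Ricci
curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018), no.~1196.

\bibitem{Gr}
A. Grigor'yan,
{\it Heat kernel and analysis on manifolds}, Amer. Math. Soc., 2009.

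\bibitem{Ham}
R.S. Hamilton,
{\it A matrix Harnack estimate for the heat equation},
Comm. Anal. Geom. 1 (1993), 113--126.

\bibitem{HuZ}
J. Huang, H.-C. Zhang,
{\it Localized elliptic gradient estimate for solutions of the heat equation on
$\RCD^*(K,N)$ metric measure spaces}, Manuscripta Math. 161 (2020), 303--324.

\bibitem{J}
R. Jiang,
{\it The Li--Yau inequality and heat kernels on metric measure spaces},
J. Math. Pures Appl. 104 (2015), 29--57.

\bibitem{JZ}
R. Jiang, H.-C. Zhang,
{\it Hamilton's gradient estimates and a monotonicity formula for heat flows on
metric measure spaces}, Nonlinear Anal. 131 (2016), 32--47.

\bibitem{Kot}
B.L. Kotschwar,
{\it Hamilton's gradient estimate for the heat kernel on complete manifolds},
Proc. Amer. Math. Soc. 135 (2007), 3013--3019.

\bibitem{Ku}
K. Kuwada,
{\it Space-time Wasserstein controls and Bakry--Ledoux type gradient estimates},
Calc. Var. Partial Differential Equations 54 (2015), 127--161.

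\bibitem{LY}
P. Li, S.-T. Yau,
{\it On the parabolic kernel of the Schr\"odinger operator},
Acta Math. 156 (1986), 153--201.

\bibitem{Dir}
{\it Li--Yau inequalities on Dirichlet spaces},
Preprint, arXiv:2612.09973 (2026).

\bibitem{Lis}
S. Lisini,
{\it Characterization of absolutely continuous curves in Wasserstein spaces},
Calc. Var. Partial Differential Equations 28 (2007), 85--120.

\bibitem{LV}
J. Lott, C. Villani,
{\it Ricci curvature for metric-measure spaces via optimal transport},
Ann. of Math. 169 (2009), 903--991.

\bibitem{O}
S. Ohta,
{\it A semigroup approach to Finsler geometry: Bakry--Ledoux's isoperimetric
inequality}, Comm. Anal. Geom. 30 (2022), 2347--2387.

\bibitem{OS1}
S. Ohta, K.-T. Sturm,
{\it Non-contraction of heat flow on Minkowski spaces},
Arch. Ration. Mech. Anal. 204 (2012), 917--944.

\bibitem{OS2}
S. Ohta, K.-T. Sturm,
{\it Bochner--Weitzenb\"ock formula and Li--Yau estimates on Finsler manifolds},
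Adv. Math. 252 (2014), 429--448.

\bibitem{Ra}
T. Rajala,
{\it Interpolated measures with bounded density in metric spaces satisfying the
curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012), 896--924.

\bibitem{SZ}
Ph. Souplet, Q.S. Zhang,
{\it Sharp gradient estimate and Yau's Liouville theorem for the heat equation on
noncompact manifolds}, Bull. London Math. Soc. 38 (2006), 1045--1053.

\bibitem{St}
K.-T. Sturm,
{\it On the geometry of metric measure spaces I, II},
Acta Math. 196 (2006), 65--131 and 133--177.

\bibitem{W}
F.-Y. Wang,
{\it Logarithmic Sobolev inequalities on noncompact Riemannian manifolds},
Probab. Theory Related Fields 109 (1997), 417--424.

\end{thebibliography}

\end{document}
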